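\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage{algpseudocode}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ctrees}{\mathbb{T}^{\mathrm{C}}}
\newcommand{\leaves}{\mathcal{L}}
\newcommand{\imesh}{M_{\mathrm{init}}}
\newcommand{\nbh}{\mathcal{N}}
\newcommand{\tot}{\mathcal{E}}
\newcommand{\adm}{\mathcal{C}}
\newcommand{\simp}{\mathcal{S}}
\newcommand{\glue}{\mathsf{P}}
\newcommand{\unit}{\mathbf{e}}
\newcommand{\Csub}{C_{\mathrm{sub}}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Near-best adaptive approximation for variational inequalities]%
{Near-best adaptive approximation \\ for variational inequalities}
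\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an adaptive finite element method for strongly monotone variational inequalities with an arbitrary pointwise convex constraint or potential. As main result, we prove that its $H^1$-error is near best with respect to all conforming bisection meshes, in any dimension and for any polynomial degree. The competing functions are unconstrained, no oscillation or Lagrange multiplier enters the bound, and the constants do not depend on the load or the constraint. The method involves local problems on stars. For the Signorini problem with a flat contact zone clamped along its rim, and for affine obstacles, we show that standard linear finite elements and explicit residual indicators suffice, up to oscillation of the load. In both settings we also obtain a C\'ea lemma and a two-sided a~posteriori bound.
\end{abstract}

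\maketitle

\section{Introduction}
\label{S:Intro}

Adaptive meshes grow by repeated subdivision of selected cells. Ideally, the selection is near best, or instance optimal: up to constants, no mesh of comparable size serves the target function better. The tree algorithms of Binev and DeVore \cite{BD} have this property, and Binev, Fierro, and Veeser \cite{BFV} achieve it within the class of conforming meshes. These algorithms evaluate local errors of the target function and therefore need to know it. In the finite element applications that motivate them, however, the target is the unknown solution of a boundary value problem.

A typical target of this kind, also mentioned in \cite[\S3]{BFV}, is the solution $u$ of an obstacle problem. It minimizes $\frac12\int_\Omega|\nabla w|^2-\langle f,w\rangle$ among all $w\in H^1_0(\Omega)$ with $w\geq\chi$. To describe our results, let $\ctrees$ be the set of bisection trees with conforming meshes. For $T\in\ctrees$, let $|T|$ count its subdivisions and let $V(T)$ be the associated space of continuous piecewise polynomials of a fixed degree. We ask for an algorithm that, starting from $f$ and $\chi$, generates trees $T_N$ with $|T_N|=N$ and functions $U_N\in V(T_N)$ such that
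\begin{equation}
\label{goal}
 \|u-U_N\|_{H^1(\Omega)}
 \leq
 C\inf\big\{\|u-v\|_{H^1(\Omega)} \mid v\in V(T),\ T\in\ctrees,\ |T|\leq cN\big\}.
\end{equation}
Up to constants, this is what tree approximation delivers when it is handed $u$.

For the planar Poisson problem, results of this type with an additional data term go back to Binev, Dahmen, and DeVore \cite{BDD}, who use coarsening, and to Diening, Kreuzer, and Stevenson \cite{DKS}, who do not. Extensions within the linear and planar setting are in \cite{IP,KS}; see also Li \cite{Li} for recent results on rates in any dimension. Less has been published on variational inequalities. Convergence for obstacle problems is proved in \cite{BCH,SV}, and Carstensen and Hu \cite{CH} obtain optimal algebraic rates for linear elements and affine obstacles. We are not aware of a near-best result.

The difficulties start on a fixed mesh. The usual substitute for C\'ea's lemma is the estimate of Falk \cite{Falk} for the Galerkin solution $U$,
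\begin{equation}
\label{falk}
 \|\nabla(u-U)\|_{L^2(\Omega)}^2
 \leq
 \inf_{v\in V(T),\ v\geq\chi}\big(\|\nabla(u-v)\|_{L^2(\Omega)}^2+2\langle\lambda,v-u\rangle\big),
\end{equation}
where $\lambda=-\Delta u-f$. Here the competitors are constrained and the last term is only linear in $v-u$. Best approximation results for mixed methods \cite{GSV} and a~posteriori bounds \cite{KVW,V01} involve the multiplier $\lambda$ or complementarity terms as well. In fact, the Galerkin solution is in general not near best in its own space; see Example~\ref{E:peak}.

We prove the following two results.
\begin{itemize}[leftmargin=5ex]
\item Inequality \eqref{goal} can be achieved, without coarsening, for every load in $H^{-1}$ and every measurable obstacle that admits a solution. More generally, Theorem~\ref{T:general} covers strongly monotone Lipschitz systems with any pointwise convex constraint or potential, on which the constants do not depend. The underlying discretization is near best on every mesh, comes with an estimator equivalent to its error, and reduces to the Galerkin method if there is no constraint or potential.
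\item For affine obstacles and for the Signorini problem with a flat contact zone and clamped rim, also in linear elasticity, the standard Galerkin method with linear elements has the same properties up to oscillation of the load; see Theorem~\ref{T:galerkin}. In particular, up to a constant and this oscillation, both the constraint and the multiplier can be removed from \eqref{falk}.
\end{itemize}
The second method is finite-dimensional throughout. The first one calls for problems on stars, which depend on finitely many parameters but are posed in $H^1$. They generalize the local dual norms of the residual that are used for equations with rough loads \cite{CDN,KV}, and some such information is needed: by Kreuzer and Veeser \cite{KV}, finitely many linear functionals of the load cannot yield an estimator equivalent to the error. Our results concern the size of the meshes; we do not bound the computational work.

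The paper is structured as follows. Section~\ref{S:Tree} provides a variant of the algorithm in \cite{BFV} that does not need to know the local errors. General variational inequalities are treated in \S\ref{S:General}, and the standard Galerkin method in \S\ref{S:Galerkin}.

\section{Tree approximation with unknown local errors}
\label{S:Tree}

\subsection{Conforming meshes and their errors}
\label{S:setup}

Let $\Omega\subset\R^d$, $d\geq2$, be a bounded polyhedral Lipschitz domain with a face-to-face simplicial mesh $\imesh$. We subdivide by the $d$-dimensional version of newest vertex bisection and suppose that $\imesh$ is labeled such that all uniform refinements are face-to-face; see Stevenson \cite[\S4]{Stevenson}. The closed simplices generated in this way are called \emph{cells}. They are uniformly shape regular.

A \emph{tree} $T$ consists of $\imesh$ and the cells created by finitely many bisections. It is \emph{conforming}, $T\in\ctrees$, if its leaves $\leaves(T)$ form a face-to-face mesh. We adopt the following notions from \cite[\S2.1]{BFV}. A \emph{subdivision patch} is the set of all cells with a given refinement edge. It is \emph{necessary} for a cell $K$ if it is subdivided in every conforming tree in which $K$ is subdivided. We shall use two facts.
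\begin{enumerate}[label=(P\arabic*),leftmargin=7ex]
\item The subdivided cells of a conforming tree form a union of patches, and subdividing a patch of leaves preserves conformity.
\item For every leaf $K$ of a conforming tree, some patch of leaves is necessary for $K$.
\end{enumerate}
To see them, note that the conformity of the uniform refinements implies that a patch consists of all cells around its edge in one uniform refinement. If only some of them were subdivided, the midpoint of the edge would be a hanging vertex, while bisecting all leaves around an edge creates none. This gives (P1). If the patch of a leaf $K$ does not consist of leaves, one of its cells descends from a leaf $K'$ of smaller generation. Every patch that is necessary for $K'$ is then necessary for $K$, and (P2) follows by induction on the generation.

We write $\Theta$ for the maximal cardinality of a patch, which is finite by shape regularity, and $|T|$ for the number of patches subdivided in $T\in\ctrees$. Thus $|T|\leq\#\leaves(T)-\#\imesh\leq\Theta|T|$.

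Suppose that every cell has a \emph{local error} $e(K)\geq0$, and set
\[
 E(T):=\sum_{K\in\leaves(T)}e(K),
 \qquad
 \sigma_n:=\min\{E(T)\mid T\in\ctrees,\ |T|\leq n\}.
\]
As in \cite{BD}, we assume \emph{weak subadditivity}: there is $\Csub\geq1$ such that
\begin{equation}
\label{subadd}
 \sum_{i}e(K_i)\leq\Csub\,e(K)
\end{equation}
for all finite families of non-overlapping cells $K_i\subseteq K$.

\subsection{Tree algorithm driven by weights}

The algorithm has no access to $e$. At iteration $n$, it only receives \emph{weights} $w_n(K)\geq0$ on the leaves of its current tree $T_n$. We require that they all vanish only if $E(T_n)=0$ and that, for some fixed $\theta\in(0,1]$, they satisfy the \emph{angle condition}
\begin{equation}
\label{angle}
 \sum_{K\in\leaves(T_n)}\sqrt{w_n(K)\,e(K)}
 \geq
 \theta\,\Big(\sum_{K\in\leaves(T_n)}w_n(K)\Big)^{1/2}E(T_n)^{1/2}.
\end{equation}
No cellwise relation between weights and local errors is assumed.

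In Algorithm~\ref{A:tree}, the leaves collect credit in proportion to their weights, and one unit of credit pays for one patch. Separating the request of a subdivision from its execution is taken from \cite{BFV}. The accounting is that of the pricing method for covering problems; cf.\ Bar-Yehuda and Even \cite{BE}.

\begin{algorithm}
\caption{Tree algorithm with weights}
\label{A:tree}
\begin{algorithmic}[1]
\State $T_0\gets\imesh$, $n\gets0$; every cell starts with credit $\beta(K)=0$
\While{the weights $w_n$ on $\leaves(T_n)$ do not all vanish}
\State normalize $w_n$ to have sum $1$
\State $t_n\gets\min\{(1-\beta(K))/w_n(K)\mid w_n(K)>0\}$; mark a minimizer $K_n^\star$
\State $\beta(K)\gets\beta(K)+t_nw_n(K)$ for all $K\in\leaves(T_n)$
\State $\beta(K_n^\star)\gets0$ \Comment{one unit is spent}
\State obtain $T_{n+1}$ by subdividing a patch of leaves that is necessary for $K_n^\star$
\State $n\gets n+1$
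\EndWhile
\end{algorithmic}
\end{algorithm}

All credits remain in $[0,1]$. Moreover, $T_n\in\ctrees$ and $|T_n|=n$ by (P1) and (P2).

\subsection{Near-best approximation under the angle condition}

\begin{theorem}[Near-best trees from weights]
\label{T:tree}
Assume \eqref{subadd} and \eqref{angle}. If Algorithm~\ref{A:tree} generates $T_N$ and $(\Theta+1)n<\theta^2N$, then
\[
 E(T_N)\leq\Csub^2\Big(\theta-\sqrt{(\Theta+1)n/N}\Big)^{-2}\sigma_n.
\]
\end{theorem}

\begin{proof}
Let $T^\star\in\ctrees$ satisfy $|T^\star|\leq n$ and $E(T^\star)=\sigma_n$, and let $I$ be the set of its subdivided cells, so that $\#I\leq\Theta n$. The first $N$ iterations spend $N$ units of credit, whence $\sum_{\ell<N}t_\ell\geq N$.

Whenever a cell in $I$ is marked, the patch that is subdivided is necessary for it and is therefore subdivided in $T^\star$. No patch is subdivided twice, so this happens at most $n$ times. In addition, each cell in $I$ retains at most one unit. The total credit given to $I$ thus satisfies
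\[
 \sum_{\ell<N}t_\ell\sum_{K\in I\cap\leaves(T_\ell)}w_\ell(K)\leq(\Theta+1)n.
\]
Consequently, for some $\ell<N$ the inner sum is at most $(\Theta+1)n/N$.

Every leaf of $T_\ell$ that is not in $I$ is contained in a leaf of $T^\star$. By \eqref{subadd}, the local errors of these leaves add up to at most $\Csub\sigma_n$. Splitting the sum in \eqref{angle} accordingly and using the Cauchy--Schwarz inequality, we get
\[
 \theta E(T_\ell)^{1/2}\leq\sqrt{(\Theta+1)n/N}\,E(T_\ell)^{1/2}+(\Csub\sigma_n)^{1/2}.
\]
It remains to note that $E(T_N)\leq\Csub E(T_\ell)$.
\end{proof}

We shall apply this theorem in the following form. For $K\in\leaves(T)$, let $\nbh(K)$ be the set of leaves that can be reached from $K$ in at most three steps between intersecting leaves, and put
\[
 \varepsilon(K):=\Big(\sum_{K'\in\nbh(K)}e(K')\Big)^{1/2}.
\]
Since $\Omega$ is Lipschitz, the leaves containing a given point are connected through facets containing that point. Hence intersecting leaves have comparable sizes and $\#\nbh(K)$ is uniformly bounded. The symbols $\lesssim$ and $\simeq$ hide constants with the dependences stated in the respective result.

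\begin{corollary}[Criterion for near-best methods]
\label{C:criterion}
Assume \eqref{subadd}. Suppose that, for each $T\in\ctrees$, we have a number $\tot(T)$ and indicators $\eta(K)\geq0$, $K\in\leaves(T)$, with
\begin{equation}
\label{criterion}
 E(T)\leq\tot(T)\leq C_*\sum_{K\in\leaves(T)}\eta(K)\,\varepsilon(K),
 \qquad
 \sum_{K\in\leaves(T)}\eta(K)^2\leq C_*E(T).
\end{equation}
Then $\tot(T)\simeq\sum_K\eta(K)^2\simeq E(T)$, and Algorithm~\ref{A:tree} with the weights
\begin{equation}
\label{weights}
 w(K):=\sum_{K'\in\nbh(K)}\eta(K')^2
\end{equation}
generates trees with $\tot(T_N)\leq C\sigma_{\lfloor cN\rfloor}$. It stops only if $\tot(T_N)=0$. All constants depend only on $C_*$, $\Csub$, and $\imesh$.
\end{corollary}

\begin{proof}
The relation $K'\in\nbh(K)$ is symmetric and $\#\nbh(K)\lesssim1$. Therefore $\sum_Kw(K)\simeq\sum_K\eta(K)^2$ and
\[
 E(T)\leq\tot(T)\lesssim\sum_K\sqrt{w(K)\,e(K)}\leq\Big(\sum_Kw(K)\Big)^{1/2}E(T)^{1/2}\lesssim E(T).
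\]
All terms in this chain are thus equivalent. This proves the equivalences and \eqref{angle} with some $\theta\gtrsim1$. Theorem~\ref{T:tree} gives the claim with $c=\theta^2/(4\Theta+4)$; the case $N=0$ is trivial.
\end{proof}

\section{Near-best approximation for general variational inequalities}
\label{S:General}

\subsection{The variational inequality and its local errors}

Let $\Gamma_D$ be a possibly empty union of closed boundary facets of $\imesh$, and equip
\[
 V:=\{w\in H^1(\Omega;\R^m)\mid w=0\text{ on }\Gamma_D\}
\]
with the $H^1$-norm $\|\cdot\|$. Let $A\colon V\to V^*$, which includes the load, satisfy
\begin{equation}
\label{monotone}
 \langle Av-Aw,v-w\rangle\geq\alpha\|v-w\|^2,
 \qquad
 \|Av-Aw\|_{V^*}\leq L\|v-w\|
\end{equation}
with $\alpha>0$. Let $\mu$ be the sum of the Lebesgue measure on $\Omega$ and the surface measure on the facets of $\imesh$. Given a Borel function $G\colon\overline\Omega\times\R^m\to[0,\infty]$ that is convex and lower semicontinuous in its second argument, we set
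\[
 j(w):=\int G\big(x,w(x)\big)\,d\mu(x),
\]
with traces on the facets, and assume that $j$ is finite somewhere on $V$. The target function is the solution $u\in V$ of
\begin{equation}
\label{VI}
 \langle Au,w-u\rangle+j(w)-j(u)\geq0\qquad\text{for all }w\in V.
\end{equation}
Recall that such an inequality in a Hilbert space is uniquely solvable whenever the operator is strongly monotone and Lipschitz and the functional is proper, convex, and lower semicontinuous: the proximal gradient map with a small step is a contraction. Here, lower semicontinuity follows from Fatou's lemma.

\begin{example}[Constraints and potentials]
If $G(x,\cdot)$ is the indicator function of a closed convex set, we obtain one- and two-sided obstacles, thin obstacles, and unilateral contact with any gap function. Tresca friction corresponds to $G(x,\xi)=g(x)|\xi_{\mathrm{tan}}|$ on a part of $\partial\Omega$. Two-phase obstacle problems and monotone reactions of any strength, given by nonnegative convex potentials, are covered as well.
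\end{example}

Fix $k\geq1$ and let $V(T)\subset V$ consist of the continuous functions that are polynomials of degree $\leq k$ on each leaf of $T$. As in \cite[\S3]{BFV}, we consider the local best errors
\[
 e_0(K):=\min_{q\in\mathbb{P}_k^m}\|\nabla(u-q)\|_{L^2(K)}^2.
\]
They satisfy \eqref{subadd} with $\Csub=1$, and $\sum_{K\in\leaves(T)}e_0(K)\leq\|u-v\|^2$ for all $v\in V(T)$. We also introduce
\[
 h_K:=|K|^{1/d},
 \qquad
 (v,w)_K:=\int_K\nabla v:\nabla w+h_K^{-2}\,v\cdot w,
 \qquad
 \|v\|_K^2:=(v,v)_K.
\]
The next lemma is essentially due to Veeser \cite{V16}. We include the short argument because we need the lower order term.

\begin{lemma}[Localization]
\label{L:local}
For every $T\in\ctrees$ there is $\Pi u\in V(T)$ such that, for all leaves $K$,
\[
 \|u-\Pi u\|_K^2\lesssim\sum_{K'\in\leaves(T),\ K'\cap K\neq\emptyset}e_0(K').
\]
The constant depends only on $\imesh$ and $k$.
\end{lemma}

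\begin{proof}
Let $q_K$ be the minimizer in $e_0(K)$ that has the same mean on $K$ as $u$. Poincar\'e's inequality gives $\|u-q_K\|_K^2\lesssim e_0(K)$. By the trace inequality and equivalence of norms on polynomials,
\[
 h_K^{d-2}\max_F|q_K-q_{K'}|^2\lesssim e_0(K)+e_0(K')
\]
if $F=K\cap K'$ is a facet, and $h_K^{d-2}\max_F|q_K|^2\lesssim e_0(K)$ if $F\subseteq K\cap\Gamma_D$ is a facet. At a Lagrange node $x$, let $\Pi u(x):=0$ if $x\in\Gamma_D$, and otherwise $\Pi u(x):=q_K(x)$ for some leaf $K\ni x$. Passing through the facets that contain $x$, we find $h_K^{d-2}|\Pi u(x)-q_K(x)|^2\lesssim\sum_{K'\ni x}e_0(K')$ for every leaf $K\ni x$. Summing over the nodes in $K$ bounds $\|\Pi u-q_K\|_K^2$.
\end{proof}

The following example shows that the constraint must not be imposed on the finite element function itself.

\begin{example}[Admissible functions are not near best]
\label{E:peak}
Fix a mesh with an interior vertex $z$ and hat function $\phi_z$. Consider the obstacle problem of \S\ref{S:Intro} with $f=0$ and $\chi=\delta-1+\phi_z$, where $\delta\searrow0$. The obstacle is at most $\delta$ and is positive only within distance $O(\delta)$ of $z$. As a point has zero capacity, $\|u\|=o(\delta)$, and so the best error in $V(T)$ is $o(\delta)$. On the other hand, every $v\in V(T)$ with $v(z)\geq\chi(z)=\delta$ has a norm of at least a fixed multiple of $\delta$. The ratio of its error to the best error is therefore unbounded, although all data are piecewise affine.
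\end{example}

\subsection{A method with local problems on stars}

Fix $T\in\ctrees$. For a vertex $z$, let $\phi_z$ be its hat function and let the \emph{star} $\omega_z$ be the interior of the union of the leaves containing $z$. Let $X_z$ be the space of functions in $H^1(\omega_z;\R^m)$ that vanish on the facets in $\Gamma_D$ containing $z$. The product $X:=\prod_zX_z$ is a Hilbert space with
\[
 (W,Y)_X:=\sum_z\sum_{K\ni z}(W_z,Y_z)_K.
\]
We define restriction $\iota\colon V\to X$, gluing $\glue\colon X\to V$, and a functional $J$ on $X$ by
\[
 (\iota w)_z:=w|_{\omega_z},
 \qquad
 \glue W:=\sum_z\phi_zW_z,
 \qquad
 J(W):=\sum_z\int_{\{\phi_z>0\}}\phi_z\,G(x,W_z)\,d\mu.
\]
The hat functions form a nonnegative partition of unity with $|\nabla\phi_z|\lesssim h_K^{-1}$ on $K$, and $G(x,\cdot)$ is convex. Hence
\begin{equation}
\label{gluing}
 \glue\iota w=w,
 \qquad
 \|\glue W\|\leq C_{\glue}\|W\|_X,
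 \qquad
 J(\iota w)=j(w),
 \qquad
 j(\glue W)\leq J(W),
\end{equation}
where $C_{\glue}$ depends only on $\imesh$. Like $j$, the functional $J$ is proper, convex, and lower semicontinuous.

Choose a parameter $\gamma\geq L^2C_{\glue}^2/\alpha$. The method seeks $U\in V(T)$ and $W\in X$ with
\begin{subequations}
\label{method}
\begin{align}
\label{method;local}
 \gamma(W-\iota U,Y-W)_X+\langle AU,\glue(Y-W)\rangle+J(Y)-J(W)&\geq0
 &&\forall Y\in X,
\\
\label{method;global}
 (W-\iota U,\iota v)_X&=0
 &&\forall v\in V(T).
\end{align}
\end{subequations}
Its indicators are given by
\begin{equation}
\label{eta-general}
 \eta(K)^2:=\sum_{z\in K}\|W_z-U\|_K^2.
\end{equation}

Let us explain the structure of \eqref{method}.
\begin{itemize}[leftmargin=5ex]
\item For given $U$, inequality \eqref{method;local} splits into independent problems on the stars: $W_z$ is the minimizer in $X_z$ of
\[
 Y\mapsto\frac\gamma2\sum_{K\ni z}\|Y-U\|_K^2+\langle AU,\phi_zY\rangle+\int_{\{\phi_z>0\}}\phi_z\,G(x,Y)\,d\mu.
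\]
If $A$ is a differential operator, $W_z$ depends only on the degrees of freedom of $U$ in $\overline{\omega_z}$. Then \eqref{method;global} is a sparse system of $\dim V(T)$ equations for $U$.
\item If $G=0$, then $\gamma(W-\iota U,Y)_X=-\langle AU,\glue Y\rangle$. So \eqref{method;global} is the Galerkin method, and the corrections $W_z-U$ represent the localized residual, in the spirit of Babu\v{s}ka and Rheinboldt \cite{BR}.
\item The method resembles the Nitsche methods for contact of Chouly, Hild, and Renard \cite{CHR}. Their pointwise projection in a weighted $L^2$-space is replaced here by a proximal map in $H^1(\omega_z)$, so that no regularity of the multiplier is needed.
\end{itemize}

\subsection{Near-best approximation without oscillation}

\begin{theorem}[General variational inequalities]
\label{T:general}
For every $T\in\ctrees$, problem \eqref{method} has a unique solution, and
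\[
 \|u-U\|^2\simeq\sum_{K\in\leaves(T)}\eta(K)^2\simeq\min_{v\in V(T)}\|u-v\|^2.
\]
If $T_N$ is generated by Algorithm~\ref{A:tree} with \eqref{weights} and \eqref{eta-general}, then the corresponding solution $U_N$ satisfies
\[
 \|u-U_N\|\leq C\min\big\{\|u-v\|\mid v\in V(T),\ T\in\ctrees,\ |T|\leq cN\big\}.
\]
All constants depend only on $\imesh$, $k$, and $\gamma/\alpha$. In particular, they are independent of $G$ and of the load.
\end{theorem}

The proof rests on the following consequence of the choice of $\gamma$.

\begin{lemma}[Coercivity]
\label{L:coercive}
For all $v,w\in V$ and $Z\in X$,
\[
 \gamma\|Z\|_X^2+\langle Av-Aw,v-w+\glue Z\rangle
 \geq
 \frac\alpha2\|v-w\|^2+\frac\gamma2\|Z\|_X^2.
\]
\end{lemma}

\begin{proof}
By \eqref{monotone}, \eqref{gluing}, and Young's inequality,
\[
 |\langle Av-Aw,\glue Z\rangle|\leq LC_{\glue}\|v-w\|\,\|Z\|_X\leq\frac\alpha2\|v-w\|^2+\frac\gamma2\|Z\|_X^2.
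\]
The strong monotonicity of $A$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:general}]
Let $Q\colon X\to V(T)$ be such that $\iota Q$ is the orthogonal projection onto $\iota V(T)$. Then \eqref{method;global} means $U=QW$, and \eqref{method;local} becomes a variational inequality in $X$ for $J$ and the Lipschitz operator $B$ defined by
\[
 \langle BW,Y\rangle:=\gamma(W-\iota QW,Y)_X+\langle AQW,\glue Y\rangle.
\]
Given $W,W'\in X$, decompose $W-W'=\iota v+Z$ orthogonally, with $v=Q(W-W')$. Lemma~\ref{L:coercive} yields
\[
 \langle BW-BW',W-W'\rangle
 =\gamma\|Z\|_X^2+\langle AQW-AQW',v+\glue Z\rangle
 \geq\frac\alpha2\|v\|^2+\frac\gamma2\|Z\|_X^2.
\]
Since $V(T)$ has finite dimension, $B$ is strongly monotone on $X$, and \eqref{method} is uniquely solvable.

Now let $(U,W)$ be the solution and $Z:=W-\iota U$, so that $\|Z\|_X^2=\sum_K\eta(K)^2$. Taking $w=\glue W$ in \eqref{VI} and using \eqref{gluing}, we get
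\[
 \langle Au,\glue W-u\rangle+J(W)-j(u)\geq0.
\]
Taking $Y=\iota u$ in \eqref{method;local}, we get
\[
 \gamma(Z,\iota u-W)_X+\langle AU,u-\glue W\rangle+j(u)-J(W)\geq0.
\]
The values $j(u)$ and $J(W)$ are finite and cancel in the sum of these inequalities. As $\iota u-W=\iota(u-U)-Z$ and $\glue W=U+\glue Z$, this sum reads
\[
 \gamma\|Z\|_X^2+\langle AU-Au,U-u+\glue Z\rangle\leq\gamma\big(Z,\iota(u-U)\big)_X.
\]
On the right-hand side, \eqref{method;global} lets us replace $U$ by $\Pi u$. Hence Lemmas~\ref{L:coercive} and~\ref{L:local} give, with $e:=e_0$,
\[
 \frac\alpha\gamma\|u-U\|^2+\sum_K\eta(K)^2
 \leq2\big(Z,\iota(u-\Pi u)\big)_X
 \lesssim\sum_K\eta(K)\,\varepsilon(K).
\]
This contains the first part of \eqref{criterion} with $\tot(T):=\|u-U\|^2$. The second part follows from it by the Cauchy--Schwarz inequality and $\sum_K\varepsilon(K)^2\lesssim E(T)$. Since $E(T)\leq\min_{v\in V(T)}\|u-v\|^2\leq\tot(T)$, Corollary~\ref{C:criterion} completes the proof.
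\end{proof}

\begin{remark}[An admissible approximation]
In accordance with Example~\ref{E:peak}, $U$ may violate the constraint. The function $\glue W$ does not, because $j(\glue W)\leq J(W)<\infty$, and it is equally accurate: $\|u-\glue W\|\leq\|u-U\|+C_{\glue}\|Z\|_X\lesssim\|u-U\|$.
\end{remark}

\begin{remark}[Inexact solution]
A fixed relative accuracy suffices. Given $\tilde W\in X$, set $\tilde U:=Q\tilde W$ and $\tilde Z:=\tilde W-\iota\tilde U$, and suppose $\|\tilde W-W\|_X\leq\tau\|\tilde Z\|_X$ with $\tau\leq\frac12$. Then
\[
 \|\tilde U-U\|+\|\tilde Z-Z\|_X\lesssim\tau\|Z\|_X\lesssim\tau E(T)^{1/2}.
\]
For small $\tau$, depending only on the constants in Theorem~\ref{T:general}, criterion \eqref{criterion} therefore persists for $\tilde U$ and the indicators built from $\tilde Z$.
\end{remark}

\section{Linear finite elements for obstacle and contact problems}
\label{S:Galerkin}

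\subsection{The Galerkin method and explicit indicators}

We now turn to two classical problems for which no local problems are needed. Let $k=1$, $f\in L^2(\Omega;\R^m)$, and
\[
 a(v,w):=\int_\Omega\mathsf{C}\nabla v:\nabla w,
 \qquad
 \adm:=\{w\in V\mid w_1\geq\chi\text{ on }\Gamma\},
\]
where $\mathsf{C}$ is a constant tensor with $a(v,v)\geq\alpha\|v\|^2$ on $V$ and $w_1$ is the first component of $w$. We assume one of the following.
\begin{enumerate}[leftmargin=6ex]
\item[(O)] \emph{Obstacle problem}: $m=1$, $\mathsf{C}$ is the identity, $\Gamma=\overline\Omega$, $\Gamma_D=\partial\Omega$, and $\chi$ is affine with $\chi\leq0$ on $\partial\Omega$.
\item[(S)] \emph{Signorini problem}: $\chi=0$, and $\Gamma$ is a union of facets of $\imesh$ that lie in one hyperplane and are not contained in $\Gamma_D$. The boundary of $\Gamma$ relative to this hyperplane is contained in $\Gamma_D$.
\end{enumerate}
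Case (S) includes thin obstacles and frictionless contact in linear elasticity, with the first coordinate along the inner normal of $\Gamma$.

Write $\lambda_v(w):=a(v,w)-\int_\Omega f\cdot w$. The solution $u\in\adm$ and its Galerkin approximation $U\in\adm\cap V(T)$ are determined by
\[
 \lambda_u(w-u)\geq0\quad\forall w\in\adm,
 \qquad
 \lambda_U(w-U)\geq0\quad\forall w\in\adm\cap V(T).
\]

To define the oscillation, extend $f$ by zero. In case (S), let $B_K:=K$. In case (O), let $B_K:=\{x\in\R^d\mid\operatorname{dist}(x,K)\leq\kappa h_K\}$, where $\kappa\geq1$ is fixed such that $B_K$ contains all neighbors of $K$ in any conforming mesh. Oscillation over neighborhoods is customary for obstacle problems; cf.\ \cite{BCH}. We set
\[
 \osc(K):=h_K\min_{q\in\R^m}\|f-q\|_{L^2(B_K)},
 \qquad
 e(K):=e_0(K)+\osc(K)^2,
\]
and $\osc(T)^2:=\sum_{K\in\leaves(T)}\osc(K)^2$. These local errors satisfy \eqref{subadd}. Indeed, the descendants $K'$ of $K$ after $i$ bisections have $h_{K'}^2=2^{-2i/d}h_K^2$, and their sets $B_{K'}\subseteq B_K$ have bounded overlap.

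Let $\simp$ consist of the leaves of $T$ and of their facets that are not contained in $\Gamma_D$. If $\bar f$ denotes the cellwise mean of $f$, integration by parts gives, for $v\in V(T)$,
\begin{equation}
\label{residual}
 \lambda_v(w)=\sum_{S\in\simp}\int_Sr_S(v)\cdot w+\int_\Omega(\bar f-f)\cdot w.
\end{equation}
The vectors $r_S(v)$ are constant: $r_K(v)=-\bar f|_K$ for a cell, while on a facet $r_S(v)$ is the sum of the outer conormal derivatives of $v$. For $r\in\R^m$ or $r\in\R$, we put
\[
 \rho_S(r):=h_S^{1-d/2}|S|\,|r|,
 \qquad
 h_S:=|S|^{1/\dim S}.
\]
This is the usual $h_S\|r\|_{L^2(S)}$ on a cell and $h_S^{1/2}\|r\|_{L^2(S)}$ on a facet.

Following the idea of full contact in Fierro and Veeser \cite{FV}, we discard the part of the residual that is a contact force. Let
\[
 p_S:=
 \begin{cases}
  \max\{r_S(U)_1,0\}&\text{if $S\subseteq\Gamma$ and $U_1=\chi$ on $S$},\\
  0&\text{otherwise},
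 \end{cases}
 \qquad
 \tilde r_S:=r_S(U)-p_S\unit_1,
\]
where $\unit_1,\dots,\unit_m$ are the unit vectors, and define
\begin{equation}
\label{eta-explicit}
 \eta(K)^2:=\osc(K)^2+\sum_{S\in\simp,\ S\subseteq K}\rho_S(\tilde r_S)^2.
\end{equation}

\subsection{Near-best approximation up to oscillation}

\begin{theorem}[Standard Galerkin method]
\label{T:galerkin}
Assume \textup{(O)} or \textup{(S)}. For every $T\in\ctrees$,
\[
 \|u-U\|^2+\osc(T)^2
 \simeq\sum_{K\in\leaves(T)}\eta(K)^2
 \simeq\min_{v\in V(T)}\|u-v\|^2+\osc(T)^2.
\]
If $T_N$ is generated by Algorithm~\ref{A:tree} with \eqref{weights} and \eqref{eta-explicit}, then the corresponding Galerkin solution $U_N$ satisfies
\[
 \|u-U_N\|^2+\osc(T_N)^2
 \leq C\min_{T\in\ctrees,\ |T|\leq cN}\Big(\min_{v\in V(T)}\|u-v\|^2+\osc(T)^2\Big).
\]
All constants depend only on $\imesh$, $\mathsf{C}$, $\alpha$, and $\kappa$.
\end{theorem}

\begin{remark}[A priori rates]
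The first statement gives the error bound $O(h^s)$, with $h$ the maximal mesh size, whenever $u\in H^{1+s}(\Omega;\R^m)$ and $0\leq s\leq1$. Nothing is assumed about the contact set or the multiplier. Optimal rates for Signorini's problem without assumptions on the contact set were obtained for $s>\frac12$ by Drouet and Hild \cite{DH}, who distinguish elements according to the portion that is in contact. Lemma~\ref{L:alternative} below provides a related alternative without regularity. Using bubble functions in an a~priori analysis is an idea of Gudi \cite{Gudi}.
\end{remark}

We prepare the proof with some standard facts. Locally, we write $h$ for any of the comparable sizes $h_S$ and $h_z:=\max_{K\ni z}h_K$. For $S\subseteq K$, the trace inequality gives
\begin{equation}
\label{trace}
 \frac{h^{d/2-1}}{|S|}\int_S|w|\lesssim\|w\|_K,
 \qquad\text{and so}\qquad
 \Big|\int_Sr\cdot w\Big|\lesssim\rho_S(r)\|w\|_K.
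\end{equation}
Testing the inequality for $u$ with $u+w$, and with $u\pm tw$ for small $t$, we see that for $w\in V$
\begin{subequations}
\begin{align}
\label{sign}
 \lambda_u(w)&\geq0&&\text{if $w_1\geq0$ on $\Gamma$},
\\
\label{compl}
 \lambda_u(w)&=0&&\text{if $|w_1|$ is bounded by a multiple of $u_1-\chi$ on $\Gamma$}.
\end{align}
\end{subequations}
Moreover, the inequalities for $u$ and $U$ imply
\begin{equation}
\label{basic}
 \alpha\|u-U\|^2\leq\lambda_U(U-u)-\lambda_u(U-u)\leq\lambda_U(w-u)
 \qquad\forall w\in\adm\cap V(T).
\end{equation}

In case (O), we have two further facts. The Lewy--Stampacchia inequality, see \cite{Rodrigues}, states that $\lambda_u$ is a function with
\begin{equation}
\label{LS}
 0\leq\lambda_u\leq\max\{-f,0\}.
\end{equation}
Next, let $z$ be a vertex of the leaf $K$. Then $\omega_z\subseteq B_K$, and if $z\in\partial\Omega$, the function $f$ vanishes on a fixed portion of $B_K$. Consequently,
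\begin{equation}
\label{load}
 h\|f\|_{L^2(\omega_z)}\lesssim
 \begin{cases}
  \osc(K)+\rho_K(\bar f|_K)&\text{in any case},\\
  \osc(K)&\text{if }z\in\partial\Omega.
 \end{cases}
\end{equation}

We call $b\in H^1(\Omega)$ a \emph{bubble} for $S\in\simp$ if it vanishes outside the leaves containing $S$ and on all facets other than $S$, and if $\|b\|_K\lesssim h^{d/2-1}$ on these leaves and $\int_Sb\gtrsim|S|$. An example is $b_S:=\prod_{z\in S}\phi_z$, which vanishes on $\Gamma$ unless $S\subseteq\Gamma$. For a bubble $b$, $v\in V(T)$, and $1\leq i\leq m$, inserting $w=b\unit_i$ in \eqref{residual} yields
\begin{multline}
\label{bubble}
 h^{1-d/2}\Big|r_S(v)_i\int_Sb-\lambda_u(b\unit_i)\Big|
\\
 \lesssim
 \sum_{K\supseteq S}\big(\|\nabla(u-v)\|_{L^2(K)}+\osc(K)\big)
 +\sum_{K\supsetneq S}\rho_K(\bar f|_K).
\end{multline}
The last sum is empty if $S$ is a cell.

From now on, let $v:=\Pi u$ and
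\[
 \varepsilon_z^2:=\sum_{K\ni z}\big(\|u-v\|_K^2+\osc(K)^2\big),
\]
so that $\sum_z\varepsilon_z^2\lesssim E(T)$ by Lemma~\ref{L:local}. The key observation is that $v$ inherits complementarity from $u$: at each vertex, either its gap or its residual is bounded by the local error.

\begin{lemma}[Small gap or small residual]
\label{L:alternative}
There is a constant $C_1$ with the following property. If $z$ is a vertex of $S\in\simp$, then $\rho_S(r_S(v))\lesssim\varepsilon_z$ in each of these situations:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=6ex]
\item $S\not\subseteq\Gamma$;
\item $S\subseteq\Gamma$ and $h_z^{d/2-1}|(v_1-\chi)(z)|>C_1\varepsilon_z$;
\item \textup{(O)} holds and $z\in\partial\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Situation (i) occurs only in case (S), where it includes all cells. We have $\lambda_u(b_S\unit_i)=0$ by \eqref{compl} and apply \eqref{bubble}, first to cells and then to facets. The same argument bounds the components $i\neq1$ in situation (ii).

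For the first component in (ii), let $S$ be a facet in case (S) or a cell in case (O). Let $q$ be the affine function that equals $v_1-\chi$ on $S$ and, if $S$ is a facet, is constant in the normal direction. With $H:=\max_S|q|$, we have $H>C_1h_z^{1-d/2}\varepsilon_z$, and $|q|+h|\nabla q|\lesssim H$ on the leaves containing $S$. Consider
\[
 b:=b_S\frac{q^2}{H^2}+b_S\frac qH\,\frac{u_1-v_1}H.
\]
The first summand is a bubble by equivalence of norms on affine functions. The second one has norm $\|\cdot\|_K\lesssim\varepsilon_z/H\lesssim h^{d/2-1}/C_1$, so by \eqref{trace} its mean on $S$ is $O(1/C_1)$. Thus $b$ is a bubble if $C_1$ is large enough. On $\Gamma$, we have $b=H^{-2}b_Sq\,(u_1-\chi)$, whence $\lambda_u(b\unit_1)=0$ by \eqref{compl}. The claim now follows from \eqref{bubble} and, in case (S), from (i).

It remains to treat, in case (O), the facets in situation (ii) and situation (iii). In both, \eqref{load} and the bound for cells in (ii) give $h\|f\|_{L^2(\omega_z)}\lesssim\varepsilon_z$. This bounds $\rho_K(\bar f|_K)$ for all $K\ni z$ and, by \eqref{LS}, also $h^{1-d/2}|\lambda_u(b_S)|$. We conclude with \eqref{bubble}.
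\end{proof}

This alternative produces a competitor for which both terms in Falk's estimate are controlled by the unconstrained local errors.

\begin{lemma}[An admissible competitor]
\label{L:competitor}
There is $\hat v\in\adm\cap V(T)$ such that
\[
 \|u-\hat v\|_K\lesssim\sum_{z\in K}\varepsilon_z\quad\text{for all leaves $K$},
 \qquad
 \lambda_u(\hat v-u)\lesssim E(T).
\]
Consequently, $\|u-U\|^2\lesssim E(T)$.
\end{lemma}

\begin{proof}
Call a vertex $z\in\Gamma\setminus\Gamma_D$ \emph{low} if $h_z^{d/2-1}(v_1-\chi)(z)\leq C_1\varepsilon_z$. We obtain $\hat v$ from $v$ by replacing $v_1(z)$ with $\chi(z)$ at all low vertices. Clearly $\hat v\in\adm$. The first bound follows once we know that
\begin{equation}
\label{low}
 h_z^{d/2-1}|(v_1-\chi)(z)|\lesssim\varepsilon_z\qquad\text{for all low }z.
\end{equation}

Only the case $h_z^{d/2-1}(v_1-\chi)(z)<-C_1\varepsilon_z$ needs an argument. Then Lemma~\ref{L:alternative} gives $|r_S(v)|\lesssim h^{-d/2}\varepsilon_z$ on all interior facets $S\ni z$. The jump of $\nabla v$ across such a facet with unit normal $\nu$ has the form $\xi\otimes\nu$, and $r_S(v)=\pm\mathsf{C}(\xi\otimes\nu)\nu$. Coercivity of $a$ implies the Legendre--Hadamard condition $\mathsf{C}(\xi\otimes\nu):(\xi\otimes\nu)\geq\alpha|\xi|^2$, and so $|\xi|\leq|r_S(v)|/\alpha$. Hence $\nabla v$ varies by $O(h^{-d/2}\varepsilon_z)$ on $\omega_z$.

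By assumption, $z$ lies in the relative interior of $\Gamma$. Therefore $\Gamma\cap\overline{\omega_z}$ contains a ball $D$, of the dimension of $\Gamma$, with center $z$ and radius $\simeq h$. The mean of an affine function over $D$ is its value at $z$. Thus the mean of $v_1-\chi$ over $D$ is $(v_1-\chi)(z)+O(h^{1-d/2}\varepsilon_z)$. By \eqref{trace}, the same holds for the mean of $u_1-\chi$, which is nonnegative. As $(v_1-\chi)(z)<0$, this proves \eqref{low}.

For the second bound, let $y:=\max\{\hat v_1-u_1,0\}$. Then $y\unit_1\in V$ and $\|y\|_K\leq\|u-\hat v\|_K$. By \eqref{sign} and \eqref{residual},
\[
 \lambda_u(\hat v-u)\leq\lambda_u(y\unit_1)
 =a(u-v,y\unit_1)+\sum_{S\in\simp}r_S(v)_1\int_Sy+\int_\Omega(\bar f-f)_1\,y.
\]
If $S\subseteq\Gamma$ and $\hat v_1=\chi$ on $S$, then $y=0$ on $S$. Every other $S$ is either not contained in $\Gamma$ or has a vertex $z$ with $\hat v_1(z)>\chi(z)$. Such a vertex is not low, and it can lie in $\Gamma_D$ only in case (O). So Lemma~\ref{L:alternative} applies to all $S$ that contribute to the sum, and \eqref{trace} gives $\lambda_u(\hat v-u)\lesssim\sum_z\varepsilon_z^2\lesssim E(T)$.

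Finally, \eqref{basic} with $w=\hat v$ yields $\alpha\|u-U\|^2\leq a(U-u,\hat v-u)+\lambda_u(\hat v-u)$, and the last claim follows from Young's inequality.
\end{proof}

The next two lemmas verify \eqref{criterion}. The first one adapts the usual lower bounds for obstacle problems; cf.\ \cite{V01}.

\begin{lemma}[Upper bound for the indicators]
\label{L:efficient}
We have $\sum_K\eta(K)^2\lesssim E(T)$.
\end{lemma}

\begin{proof}
For $S\in\simp$, let $\delta_S$ be the sum of $\|\nabla(u-U)\|_{L^2(K)}+\osc(K)$ over the leaves $K$ that intersect $S$. We claim that
\begin{equation}
\label{eff}
 \rho_S(\tilde r_S)\lesssim\delta_S+\sum_{K\supsetneq S}\rho_K(\bar f|_K).
\end{equation}
For each component $i$, we use \eqref{bubble} with $U$ in place of $v$ and with $b=b_S$.

\emph{Case 1:} $i\neq1$ or $S\not\subseteq\Gamma$. Then $\lambda_u(b_S\unit_i)=0$.

\emph{Case 2:} $i=1$, $S\subseteq\Gamma$, and $U_1=\chi$ on $S$. Then $\lambda_u(b_S\unit_1)\geq0$, so that \eqref{bubble} bounds the negative part of $r_S(U)_1$. Only this part enters $\tilde r_S$.

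\emph{Case 3:} $i=1$, $S\subseteq\Gamma$, and $U_1(z)>\chi(z)$ at a vertex $z$ of $S$. If $z\notin\Gamma_D$, then $\lambda_U(\phi_z\unit_1)=0$. Since $0\leq b_S\leq\phi_z$, we deduce from \eqref{sign} that
\[
 0\leq\lambda_u(b_S\unit_1)\leq\lambda_u(\phi_z\unit_1)=a(u-U,\phi_z\unit_1)\lesssim h^{d/2-1}\delta_S.
\]
If $z\in\Gamma_D$, we are in case (O), and the same bound for $\lambda_u(b_S)$ follows from \eqref{LS} and \eqref{load}. This establishes \eqref{eff}.

It remains to control the last sum in \eqref{eff} for a facet $S$. In case (S), we have $\tilde r_K=-\bar f|_K$ for all leaves, and \eqref{eff} for cells applies. In case (O), if $U=\chi$ on both leaves at $S$, then $\tilde r_S=0$ and there is nothing to prove. Otherwise $\tilde r_K=-\bar f|_K$ for one of them, and \eqref{load} bounds the sum by a multiple of $\delta_K$. Altogether, $\sum_K\eta(K)^2\lesssim\|u-U\|^2+\osc(T)^2$, and Lemma~\ref{L:competitor} finishes the proof.
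\end{proof}

\begin{lemma}[Indicators and local errors are correlated]
\label{L:correlated}
We have
\[
 \|u-U\|^2+\osc(T)^2\lesssim\sum_K\eta(K)\,\varepsilon(K).
\]
\end{lemma}

\begin{proof}
The bound for $\osc(T)^2$ is immediate. For the error, the difficulty is that the contact forces $p_S$ are not controlled by the indicators. Put $\eta_z:=\sum_{K\ni z}\eta(K)$ and
\[
 R:=\sum_K\sum_{z,z'\in K}\eta_z\,\varepsilon_{z'}.
\]
Lemma~\ref{L:local} and the definition of $\nbh(K)$ show that $R\lesssim\sum_K\eta(K)\varepsilon(K)$.

With a constant $C_2$ to be chosen, call $S\in\simp$ \emph{strong} if $p_S>0$ and $\rho_S(p_S)\geq C_2\sum_{z\in S}\eta_z$. For such $S$, we introduce the scaled mean gap
\[
 g_S:=\frac{h_S^{d/2-1}}{|S|}\int_S(u_1-\chi)\geq0,
 \qquad\text{and set}\qquad
 \Lambda:=\sum_{S\text{ strong}}g_S\sum_{z\in S}\eta_z.
\]
Let $w$ arise from $\hat v$ by replacing $\hat v_1(z)$ with $\chi(z)$ at all vertices of strong simplices. If such a vertex lies in $\Gamma_D$, then $\chi(z)=U_1(z)=0$. Hence $w\in\adm\cap V(T)$ and $w_1\leq\hat v_1$. By \eqref{basic} and \eqref{residual},
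\begin{equation}
\label{split}
 \alpha\|u-U\|^2
 \leq\Big[\sum_{S}\int_S\tilde r_S\cdot(w-u)+\int_\Omega(\bar f-f)\cdot(w-u)\Big]
 +\sum_Sp_S\int_S(w_1-u_1).
\end{equation}

Let $z$ be a vertex of a strong $S\subseteq K$. Since $\hat v_1-\chi$ is affine and nonnegative on $S$, its value at $z$ is at most $d+1$ times its mean on $S$. So \eqref{trace} gives
\[
 h^{d/2-1}|(\hat v-w)(z)|\lesssim g_S+\|u-\hat v\|_K.
\]
By \eqref{trace}, the bracket in \eqref{split} is bounded by a multiple of
\[
 \sum_K\eta(K)\|w-u\|_K
 \lesssim\sum_K\eta(K)\|u-\hat v\|_K+\sum_z\eta_z\,h_z^{d/2-1}|(\hat v-w)(z)|.
\]
In view of Lemma~\ref{L:competitor}, the bracket is therefore at most $C_3(R+\Lambda)$, with $C_3$ independent of $C_2$.

We turn to the last sum in \eqref{split}. If $S$ is strong, then $w_1=\chi$ on $S$ and
\[
 p_S\int_S(w_1-u_1)=-\rho_S(p_S)\,g_S\leq-C_2\,g_S\sum_{z\in S}\eta_z.
\]
If $S\subseteq K$ is not strong, then $\rho_S(p_S)\leq C_2\sum_{z\in S}\eta_z$ and
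\[
 p_S\int_S(w_1-u_1)\leq p_S\int_S(\hat v_1-u_1)\lesssim C_2\|u-\hat v\|_K\sum_{z\in S}\eta_z.
\]
Thus the last sum is at most $-C_2\Lambda$ plus a multiple of $C_2R$. With the choice $C_2:=C_3$, the terms containing $\Lambda$ cancel and we arrive at $\|u-U\|^2\lesssim R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:galerkin}]
Set $\tot(T):=\|u-U\|^2+\osc(T)^2$ and note that
\[
 E(T)\leq\min_{w\in V(T)}\|u-w\|^2+\osc(T)^2\leq\tot(T).
\]
Lemmas~\ref{L:efficient} and~\ref{L:correlated} then verify \eqref{criterion}, and both assertions follow from Corollary~\ref{C:criterion}.
\end{proof}

\end{document}
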